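\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,a4wide}

\title[A $G_2$-manifold without K3 surfaces]{A compact 7-manifold of holonomy $G_2$ without K3 surfaces and a simply-connected Calabi--Yau 3-fold with $h^{1,1}=h^{2,1}=1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\qi}{\mathbf{i}}
\newcommand{\qj}{\mathbf{j}}
\newcommand{\qk}{\mathbf{k}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\half}{\tfrac12}
\newcommand{\we}{\wedge}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Ker}{Ker}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
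\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\renewcommand{\theenumi}{\textup{(\roman{enumi})}}
\renewcommand{\labelenumi}{\theenumi}

\begin{document}

\begin{abstract}
We construct a simply-connected compact 7-manifold with holonomy $G_2$ whose first Pontryagin class is divisible by $40$ modulo torsion. It contains no K3 surface that is coassociative or has trivial normal bundle. In particular, it has no K3 fibration and is not homeomorphic to any twisted or extra-twisted connected sum. The manifold is fibred by tori over a Euclidean cone manifold, a dihedral cover of the 3-sphere branched along the figure-eight knot. Over the same base we obtain a simply-connected projective Calabi--Yau 3-fold with $h^{1,1}=h^{2,1}=1$.
\end{abstract}

\maketitle

\section{Introduction}

Metrics with holonomy $G_2$ on compact 7-manifolds have so far been found only by gluing. Joyce \cite{joyce96,joyce00} obtained the first examples by resolving flat orbifolds $T^7/\Gamma$, and Joyce and Karigiannis \cite{JK} later treated certain orbifolds which are not flat. Kovalev's twisted connected sum \cite{kovalev03} joins two asymptotically cylindrical pieces along a neck with cross-section $T^2\times K3$. It was developed by Corti, Haskins, Nordstr\"om and Pacini \cite{CHNP}, has an `extra-twisted' variant \cite{CGN,nordstrom}, and accounts for the great majority of known examples. Kovalev and Nordstr\"om \cite{KN} showed that the methods overlap: one of Joyce's manifolds can be deformed so that it is pulled apart along $T^2\times K3$, and it then becomes a twisted connected sum.

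K3 surfaces play a central part in this picture. Every twisted connected sum is fibred by them, with some singular fibres. Donaldson \cite{donaldson} proposed coassociative K3 fibrations as a general framework for constructing $G_2$-manifolds, and such fibrations underlie the duality between M-theory and the heterotic string \cite{GYZ}. It is natural to ask whether every compact manifold of holonomy $G_2$ can be pulled apart along $T^2\times K3$, or is at least K3-fibred. Crowley and Nordstr\"om \cite{CN} found a Joyce manifold whose $\nu$-invariant is odd, which prevents it from being an ordinary twisted connected sum. Odd values do occur for extra-twisted connected sums, however, so this does not decide either question.

In this paper we show that the answer to both questions is negative, even up to homeomorphism. Our first main result, Theorem~\ref{g2thm}, provides a simply-connected compact manifold $M$ of holonomy $G_2$ whose first Pontryagin class takes values in $40\Z$ on integral 4-cycles. A K3 surface with trivial normal bundle would give the value $-48$; this is the observation used in \cite[\S4]{CHNP} to bound the divisibility of $p_1$ for twisted connected sums. So $M$ contains no such surface, and a similar count excludes coassociative K3 surfaces. To our knowledge, no compact manifold of holonomy $G_2$ had been shown to have either property.

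Our second main result, Theorem~\ref{cythm}, is a simply-connected projective Calabi--Yau 3-fold with $h^{1,1}=h^{2,1}=1$. These are the smallest Hodge numbers that a non-rigid Calabi--Yau 3-fold can have; see \cite{CCM} for a survey of small Hodge numbers. They were first realized by Braun \cite{braun}, on 3-folds with fundamental groups of order $24$ whose universal cover has $h^{1,1}=h^{2,1}=20$. Lee obtained simply-connected Moishezon examples by smoothing normal crossing varieties, see \cite{lee}. We know of no earlier example shown to be both simply-connected and projective.

Both manifolds come from flat torus bundles over a flat 3-manifold with cone singularities along a link. In \S\ref{existsec} we explain how to compactify such a bundle and give it a torsion-free $G_2$-structure. The local models are Hein's isotrivial ALG metrics on elliptic surfaces \cite{hein}, and the final perturbation uses Joyce's existence theorem. The method is modelled on the description of collapsing elliptic K3 surfaces by Gross and Wilson \cite{GW} and by Chen, Viaclovsky and Zhang \cite{CVZ}. Semi-flat torus fibrations of $G_2$-manifolds were studied in \cite{GYZ,baraglia}.

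The cone angles may exceed $\pi$, so the base need not be an orbifold. In \S\ref{exsec} we use this freedom to pass from the Euclidean orbifold of the figure-eight knot to a 10-fold branched cover, which is singular along five circles with angle $4\pi/3$. The topology of the total spaces is computed in \S\ref{topsec}. Each circle contributes $-8$ times an integral class to $p_1$. A calculation with the knot group shows that the five classes agree modulo torsion, and this gives the factor $40$.

In \S\ref{pullsec} we deduce the statements about K3 surfaces. We also show that no deformation of our $G_2$-structure can be pulled apart along a flat cross-section. We do not decide whether it can be pulled apart along a cross-section with holonomy exactly $SU(3)$.

\section{Preliminaries}

\subsection{Torsion-free $G_2$-structures}

We follow the conventions of \cite[Ch.~10--11]{joyce00}. A $G_2$-structure is given by a 3-form $\varphi$, which determines a metric $g_\varphi$ and a 4-form $\Theta(\varphi)=*_\varphi\varphi$. It is \emph{torsion-free} if $\varphi$ and $\Theta(\varphi)$ are closed. On a compact manifold, the holonomy is then all of $G_2$ if and only if the fundamental group is finite \cite[Propn.~10.2.2]{joyce00}. A Calabi--Yau 3-fold $W$ with K\"ahler form $\omega$ and normalized holomorphic volume form $\Omega$ gives a torsion-free $G_2$-structure on $\R_\tau\times W$, with
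\begin{equation}\label{su3}
\varphi=d\tau\we\omega+\re\Omega,\qquad \Theta(\varphi)=\half\omega^2-d\tau\we\im\Omega .
\end{equation}

\begin{thm}[{\cite[Theorem 11.6.1]{joyce00}}]\label{joycethm}
Given $c_1,c_2,c_3>0$, there are $s_0,C>0$ with the following property. Let $0<s<s_0$, let $\tilde\varphi$ be a closed $G_2$-structure on a compact 7-manifold, and let $\psi$ be a 3-form with $d^*\psi=d^*\tilde\varphi$. Suppose that
\[
\|\psi\|_{L^2}\le c_1s^4,\qquad \|\psi\|_{C^0}\le c_1s^{1/2},\qquad \|d^*\psi\|_{L^{14}}\le c_1,
\]
that the injectivity radius is at least $c_2s$, and that the curvature is bounded by $c_3s^{-2}$. Then $\tilde\varphi$ is cohomologous to a torsion-free $G_2$-structure $\varphi$ with $\|\varphi-\tilde\varphi\|_{C^0}\le Cs^{1/2}$.
\end{thm}

We write the flat model using the quaternions $\HH$, with units $\qi,\qj,\qk$. Let $\kappa_1,\kappa_2,\kappa_3$ be the K\"ahler forms on $\HH$ for left multiplication by $\qi,\qj,\qk$, and let $x_1,x_2,x_3$ be the coordinates on $\im\HH$. On $\im\HH\oplus\HH$ put
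\begin{equation}\label{flat}
\varphi_0=-dx_1\we dx_2\we dx_3+\sum_m dx_m\we\kappa_m .
\end{equation}
This is of the form \eqref{su3}, with
\[
\tau=x_1,\quad w=x_2-ix_3,\quad \omega=\tfrac i2dw\we d\bar w+\kappa_1,\quad \Omega=dw\we(\kappa_2+i\kappa_3).
\]
It is preserved by the group $SO(4)$ of transformations
\begin{equation}\label{so4}
(x,y)\mapsto(pxp^{-1},\,pyq),\qquad p,q\in Sp(1).
\end{equation}

\subsection{Torus bundles over Euclidean cone manifolds}\label{conesub}

By a \emph{Euclidean cone manifold} we mean a closed connected oriented 3-manifold $B$ with a link $L$ and a flat metric on $B\setminus L$ of the following kind. Each component $\ell$ of $L$ has a neighbourhood isometric to the quotient, by a screw motion, of a tube $\{r<\varepsilon\}$ with metric
\[
d\tau^2+dr^2+\beta^2r^2d\theta^2,\qquad \tau\in\R,\quad \theta\in\R/2\pi\Z .
\]
The number $2\pi\beta$ is the \emph{cone angle} along $\ell$. We always assume $0<\beta<1$.

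\begin{defn}\label{admdef}
An \emph{admissible torus bundle} over $B$ is given by a lattice $\Lambda\subset\HH$ and an action of $\pi_1(B\setminus L)$ on $\im\HH\oplus\HH$ by transformations \eqref{so4}, such that
\begin{enumerate}
\item the action on $\im\HH$ is the linear holonomy of $B\setminus L$;
\item the action on $\HH$ preserves $\Lambda$;
\item each meridian of $L$ fixes a 2-plane in $\HH$ pointwise.
\end{enumerate}
\end{defn}

Let $M^*$ be the total space of the associated flat bundle with fibre $\HH/\Lambda$. The form \eqref{flat} defines a flat $G_2$-structure on $M^*$. We now describe $M^*$ near a component $\ell$ of $L$.

Choose the axes so that $\ell$ points in the $x_1$-direction. A meridian $\mu$ increases $\arg w$ by $2\pi\beta$ and preserves $\omega$ and $\Omega$. Therefore it is complex linear on $\HH$, with determinant $e^{-2\pi i\beta}$. By (iii), there are unitary coordinates $z,z'$ on $\HH$ with $\kappa_2+i\kappa_3=dz\we dz'$ and
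\[
\mu(z,z')=(e^{-2\pi i\beta}z,\,z').
\]
The $z$-axis and the $z'$-axis are the image and the kernel of $\mu-1$, so they cover elliptic curves $E$ and $E'$ in $\HH/\Lambda$. As $E$ has a rotation by $e^{-2\pi i\beta}$,
\begin{equation}\label{angles}
\beta\in\{\tfrac16,\tfrac14,\tfrac13,\tfrac12,\tfrac23,\tfrac34,\tfrac56\}.
\end{equation}
We have $\HH/\Lambda=(E\times E')/F$, for a finite group $F$ of translations which acts freely on each factor. Since $(\mu-1)\Lambda$ is contained in the lattice of $E$, the action of $F$ on $E$ commutes with the rotation.

Let $w$ range over the universal cover $\widetilde{\C^*}$ of $\C^*$, and define
\[
N^*=(\widetilde{\C^*}\times E)/\langle\mu\rangle,\qquad
\omega_0=\tfrac i2(dw\we d\bar w+dz\we d\bar z),\qquad \sigma=dw\we dz .
\]
Then $\omega_0^2=\half\sigma\we\bar\sigma$, and $t=w^{1/\beta}$ is a well-defined map $N^*\to\C^*$. Let $K$ be the group of automorphisms of $N^*$ of the form $(w,z)\mapsto(e^{i\vartheta}w,g(z))$, where $\vartheta\in\R$ and $g$ is an automorphism of the curve $E$ commuting with the rotation. There are finitely many such $g$, so $K$ is compact. It contains $F$ and the involution $z\mapsto-z$.

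The part of $M^*$ over a punctured tubular neighbourhood of $\ell$ is
\begin{equation}\label{local}
\bigl(\R\times N^*_{|w|<\varepsilon}\times E'\bigr)/\Pi ,
\end{equation}
where $\Pi$ is generated by $F$ and a longitude of $\ell$. The longitude commutes with $\mu$, so it preserves $E$ and $E'$. Thus $\Pi$ acts on the three factors separately: by translations on $\R$, through $K$ on $N^*$, and by holomorphic isometries on $E'$. It preserves $\sigma\we dz'$ and acts freely on $\R\times E'$.

\section{Existence of torsion-free $G_2$-structures on torus fibrations}\label{existsec}

We compactify $M^*$ by replacing $N^*$ in \eqref{local} with its relatively minimal model $N\to\C$, which is described in \S\ref{surfsub}. Since $\Pi$ acts freely on $\R\times E'$, the result is a smooth compact 7-manifold $M$. The projection extends to a map $f:M\to B$, and the zero section extends to a section of $f$.

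\begin{thm}\label{existthm}
For every admissible torus bundle, $M$ has a continuous family of torsion-free $G_2$-structures $\varphi_s$, $0<s<s_0$, whose metrics converge to $B$ in the Gromov--Hausdorff sense as $s\to0$.
\end{thm}

The proof needs a Ricci-flat K\"ahler metric on $N$ asymptotic to $\omega_0$. Such metrics are due to Hein \cite{hein}. We also need a $K$-invariant potential, so we give the construction in our setting before carrying out the gluing.

\subsection{The elliptic surfaces}\label{surfsub}

Put $d=1-\beta$. Write $E$ as $y^2=x^3+A_4x+A_6$ with $dz=dx/y$. If the rotation has order $3$ or $6$ then $A_4=0$, and if it has order $4$ then $A_6=0$. So only integer powers of $t$ occur in the Weierstrass fibration
\begin{equation}\label{weier}
y^2=x^3+A_4t^{4d}x+A_6t^{6d},\qquad t\in\C .
\end{equation}
As $d<1$, its singularities are rational double points. Let $N$ be the minimal resolution. The form $dt\we dx/y$ is holomorphic and nowhere zero on $N$. The substitution $(x,y)\mapsto(t^{-2d}x,t^{-3d}y)$ identifies $N\setminus\{t=0\}$ with $N^*$, and under it $dt\we dx/y=\beta^{-1}\sigma$.

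The rotations and dilations of $w$ act linearly on \eqref{weier}, so they extend to $N$. The automorphisms $g$ of $E$ above act birationally over $\C$, so they extend by the uniqueness of relatively minimal models \cite[Ch.~III]{BHPV}. Hence $K$ acts on $N$. The zero section extends as the section at infinity of \eqref{weier}.

\begin{ex}\label{typeIV}
Our examples will use $\beta=\frac23$. Put $\varpi=e^{2\pi i/3}$. Then
\[
N\cong\{y_1^3+y_2^3=t\,y_0^3\}\subset\C\times\C P^2 .
\]
Indeed, this surface is smooth and relatively minimal, and replacing $y_0$ by $t^{1/3}y_0$ identifies it with $N^*$ over $t\ne0$. The fibre $N_0$ over $t=0$ consists of three lines through the point $o=[1:0:0]$ (Kodaira type IV). In particular $\chi(N)=\chi(N_0)=4$, and $K$ fixes $o$.

The map $[y_0:y_1:y_2]\mapsto[y_0:\varpi y_1:\varpi^2y_2]$ has no fixed points on the smooth fibres. It therefore generates the group of three translations of $E$ that commute with the rotation. It permutes the three lines of $N_0$ cyclically.
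\end{ex}

\subsection{Ricci-flat metrics on the surfaces}

\begin{prop}\label{algprop}
There are a K\"ahler form $\omega_1$ and a smooth function $u$ on $N$, both $K$-invariant, such that
\begin{enumerate}
\item $\omega_1=\omega_0$ outside a compact set;
\item $\omega_N=\omega_1+\ddb u$ is a K\"ahler form with $\omega_N^2=\half\sigma\we\bar\sigma$;
\item $|\nabla^ku|=O(|w|^{-k})$ as $|w|\to\infty$, for each $k\ge0$.
\end{enumerate}
\end{prop}

\begin{proof}
As $N$ is quasi-projective, averaging and scaling give a $K$-invariant K\"ahler form $\kappa$ for which the fibres have the same area as for $\omega_0$. Pull $\kappa-\omega_0$ back to the finite cyclic cover $\C^*\times E$ of $N^*$. The involution $z\mapsto-z$ acts as $-1$ on $H^1(\C^*)\otimes H^1(E)$, so $\kappa-\omega_0=d\gamma$ for an invariant real 1-form $\gamma$. The involution also acts as $-1$ on
\[
H^1(\C^*\times E,\mathcal O)=\mathcal O(\C^*)\otimes H^1(E,\mathcal O),
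\]
so $\gamma^{0,1}$ is $\bar\partial$-exact. After averaging we obtain a $K$-invariant real function $v$ on $N^*$ with $\kappa=\omega_0+\ddb v$.

Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
\[
\omega_1=\omega_0+\ddb\bigl(\chi(|w|)v\bigr)+t^*(\zeta_1+\zeta_2),
\]
where $\zeta_1,\zeta_2$ are rotation-invariant 2-forms with compact support in $\C^*$. This equals $\kappa$ near $t=0$. On each smooth fibre it restricts to $(1-\chi)\omega_0+\chi\kappa$, which is positive. So, with $\zeta_2=0$, it is positive if we take $\zeta_1\ge0$ to be large on $\{1\le|w|\le2\}$.

We choose $\zeta_2$ with support further out. Positivity is kept as long as $\zeta_2>-\frac i2dw\we d\bar w$. The cone has infinite area, so this allows $\int\zeta_2$ to be any real number. The term $\zeta_2$ adds $2\operatorname{area}(E)\int\zeta_2$ to the following integral, so we can arrange that
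\begin{equation}\label{integral}
\int_N\bigl(\omega_1^2-\half\sigma\we\bar\sigma\bigr)=0 .
\end{equation}

We now use the existence theorem of Tian and Yau \cite[Theorem 1.1]{TY}, in the form given by Hein \cite{hein}. It applies to complete K\"ahler manifolds of bounded geometry which satisfy the quadratic growth condition $\mathrm{SOB}(2)$. This condition asks that large annuli be connected, that $\operatorname{Ric}\ge-Cr^{-2}$, and that both the ball of radius $r$ about a base point and the balls of radius $r/2$ at distance $r$ have volume comparable to $r^2$. All of this holds for $\omega_1$ by (i). The conclusion is that, for compactly supported $h$ with $\int(e^h-1)\omega_1^2=0$, there is a K\"ahler form $\omega_1+\ddb u$ with square $e^h\omega_1^2$, where $u$ is bounded with all its derivatives. In view of \eqref{integral} this gives (ii), with $\omega_N$ uniformly equivalent to $\omega_1$.

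For $g\in K$, the bounded function $g^*u-u$ satisfies $\ddb(g^*u-u)\we(\omega_N+g^*\omega_N)=0$. It is thus harmonic for a complete metric of quadratic volume growth, and hence constant \cite{CY}. Iterating $g$ shows that the constant is zero, since $u$ is bounded. So $u$ is $K$-invariant.

For (iii), take a point with $|w|=R$ large. Unwrap $E$ to regard $u$ as a function on a ball of radius $R/2$ in flat $\C^2$, centred at that point. On the ball of radius $\half$, the function $\tilde u(\xi)=R^{-2}u(R\xi)$ satisfies $(\omega_0+\ddb\tilde u)^2=\omega_0^2$. Its complex Hessian is bounded uniformly in $R$, and $|\tilde u|\le CR^{-2}$. The Evans--Krylov estimate \cite[Ch.~2]{siu} and elliptic regularity give uniform interior bounds on all derivatives of $\tilde u$. We can then read
\[
\ddb\tilde u\we(2\omega_0+\ddb\tilde u)=0
\]
as a homogeneous linear elliptic equation with uniformly controlled coefficients. The Schauder estimates give $|\nabla^k\tilde u(0)|\le C_kR^{-2}$, which is (iii).
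\end{proof}

\subsection{Proof of Theorem \ref{existthm}}\label{gluesub}

We may scale $B$ so that the tubular neighbourhoods \eqref{local} exist and are disjoint for $\varepsilon=3$. Now multiply all lengths in $B$ by a large number $R$, leaving the fibres unchanged. The dilations of $N$ identify the resulting compact manifolds for different $R$. The part of $M$ over the neighbourhood of $\ell$ becomes $(\R\times N_{|w|<3R}\times E')/\Pi$. On it define
\begin{gather*}
\omega_R=\omega_1+\ddb\bigl(\chi(|w|/R)\,u\bigr)+\tfrac i2dz'\we d\bar z',\qquad \Omega=\sigma\we dz',\\
\phi_R=d\tau\we\omega_R+\re\Omega,\qquad \upsilon_R=\half\omega_R^2-d\tau\we\im\Omega .
\end{gather*}
These forms are closed and $\Pi$-invariant. For $|w|\ge2R$, the forms $\phi_R$ and $\upsilon_R$ are the flat $G_2$-structure of $M^*$ and its dual 4-form. So they extend to closed forms on $M$.

Where $|w|\le R$, the pair $(\omega_R,\Omega)$ is a Calabi--Yau structure, and $\Theta(\phi_R)=\upsilon_R$ by \eqref{su3}. Where $R\le|w|\le2R$, Proposition~\ref{algprop}(iii) shows that $\phi_R$ and $\upsilon_R$ differ from the flat forms by $O(R^{-2})$, and that their derivatives are $O(R^{-3})$. Hence $\phi_R$ is a $G_2$-structure for large $R$, and the 3-form $\psi_R=*(\Theta(\phi_R)-\upsilon_R)$ satisfies
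\[
d^*\psi_R=d^*\phi_R,\qquad|\psi_R|=O(R^{-2}),\qquad|\nabla\psi_R|=O(R^{-3}).
\]
Its support has volume $O(R^3)$. Every unit ball in $M$ is $C^2$-close to a ball in one of the fixed manifolds $\R^3\times\HH/\Lambda$ and $\R\times(N\times E')/F$, which have bounded geometry. So the curvature is bounded above, and the injectivity radius below, uniformly in $R$.

Put $s=1/R$, $\tilde\varphi_s=s^3\phi_R$ and $\psi=s^3\psi_R$. This multiplies lengths by $s$. In the new metric $|\psi|$ and $|d^*\psi|$ are $O(s^2)$, and their support has volume $O(s^4)$. Therefore
\[
\|\psi\|_{L^2}=O(s^4),\qquad\|\psi\|_{C^0}=O(s^2),\qquad\|d^*\psi\|_{L^{14}}=O(s^2),
\]
and all the hypotheses of Theorem~\ref{joycethm} hold. We obtain torsion-free $G_2$-structures $\varphi_s$ cohomologous to $\tilde\varphi_s$. They depend continuously on $s$, being uniform limits of Joyce's iteration (cf.~the proof of \cite[Propn.~6.6]{KN}). The metrics of $\tilde\varphi_s$ converge to $B$ by construction. So do those of $\varphi_s$, because $\|\varphi_s-\tilde\varphi_s\|_{C^0}=O(s^{1/2})$. This proves Theorem~\ref{existthm}.

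\section{Constructing the examples}\label{exsec}

\subsection{A dihedral cover of the figure-eight orbifold}

The quotient of $\R^3$ by the space group $P2_13$ is the 3-sphere, with cone angle $2\pi/3$ along the figure-eight knot \cite{dunbar,HLM}. Its linear holonomy group is the rotation group of a tetrahedron. The knot group has the presentation
\begin{equation}\label{pres}
G=\langle a,b\mid ha=bh\rangle,\qquad h=a^{-1}bab^{-1},
\end{equation}
where $a$ and $b$ are meridians. We put $c=ba^{-1}$, so that $h=a^{-1}cac^{-1}$. Let $\epsilon:G\to\Z$ be the homomorphism sending $a$ and $b$ to $1$.

Imposing $a^2=1$ in \eqref{pres} gives the dihedral group $D=\langle a,b\mid a^2,b^2,(ab)^5\rangle$ of order $10$. In $D$ we have $c=h^2$, and $h$ generates the subgroup $\Z_5$. Let $G'$ be the kernel of $G\to D$, and let $B\to S^3$ be the corresponding branched cover. Since $G'$ is generated by the conjugates of $a^2$, the manifold $B$ is simply-connected.

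The longitude of a knot lies in the second derived subgroup of its group, so it maps to $1$ in $D$. Hence the pre-image $L$ of the knot has five components, which are permuted cyclically by $\Z_5$. (This link was studied by Walsh \cite{walsh}.) The branching has order $2$, so $B$ is a Euclidean cone manifold with all cone angles equal to $4\pi/3$.

\subsection{Two torus bundles}\label{bundlesub}

Let $\alpha=-\half(1+\qi+\qj+\qk)$. It has order $3$, and conjugation by it sends $\qi\mapsto\qj\mapsto\qk\mapsto\qi$. Define $p:G\to Sp(1)$ by
\begin{equation}\label{lift}
p(a)=\alpha,\quad p(b)=-\qi\alpha,\qquad\text{so that}\qquad p(c)=-\qi,\quad p(h)=-\qj .
\end{equation}
Both sides of the relation in \eqref{pres} map to $-\qj\alpha$, so $p$ is well-defined. Let $\rho$ be the action of $G$ on $\im\HH$ by conjugation with $p$.

We may identify $\rho$ with the linear holonomy of the orbifold. Indeed, each of the two representations sends $a$ and $b$ to distinct conjugate elements of order $3$ in the tetrahedral group. There are $24$ such pairs, and the octahedral group acts on them freely, hence transitively.

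Consider the following actions of $G$ on $\HH$, with invariant lattices:
\begin{align*}
r_1(g)y&=p(g)\,y\,\alpha^{\epsilon(g)},&\Lambda_1&=\Z\qi+\Z\qj+\Z\qk+\Z\alpha,\\
r_0(g)y&=p(g)\,y\,p(g)^{-1},&\Lambda_0&=\Z\oplus\Lambda_{\mathrm{ev}} .
\end{align*}
Here $\Lambda_1$ is the ring of Hurwitz integers, and $\Lambda_{\mathrm{ev}}\subset\Z\qi+\Z\qj+\Z\qk$ consists of the vectors with even coordinate sum. Restricted to $G'=\pi_1(B\setminus L)$, each pair $(\rho,r_m)$ satisfies (i) and (ii) of Definition~\ref{admdef}.

\begin{lem}\label{Flem}
Both bundles are admissible, and $F$ has order $3$ along every component of $L$.
\end{lem}

\begin{proof}
The meridians of $L$ are conjugate in $G$ to $a^{\pm2}$, so it suffices to examine $a^2$. Let $\Lambda_A$ be the lattice of vectors in $\Z\qi+\Z\qj+\Z\qk$ with coordinate sum zero. It has covolume $\sqrt3$ in the plane orthogonal to $\R+\R\alpha$.

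The map $r_1(a^2)$ fixes that plane and multiplies $\R+\R\alpha$ by $\alpha$. The two planes meet $\Lambda_1$ in $\Lambda_A$ and in $\Z[\alpha]$, which has covolume $\sqrt3/2$. As $\Lambda_1$ has covolume $\half$, we get $|F|=3$.

The map $r_0(a^2)$ rotates the plane of $\Lambda_A$ and fixes $\R+\R\alpha$. The two planes meet $\Lambda_0$ in $\Lambda_A$ and in $\Z\oplus2\Z(\qi+\qj+\qk)$, which has covolume $2\sqrt3$. As $\Lambda_0$ has covolume $2$, again $|F|=3$.
\end{proof}

From now on, $M$ denotes the compact 7-manifold obtained from $(r_1,\Lambda_1)$. The manifold obtained from $(r_0,\Lambda_0)$ splits off the circle $\R/\Z$. It is $S^1\times X_0$, where $X_0$ is a compact 6-manifold fibred over $B$ with general fibre $\im\HH/\Lambda_{\mathrm{ev}}$. Both bundles are pulled back from the knot complement, and $\Z_5$ permutes the components of $L$ freely. So $\Z_5$ acts on $M$ and on $X_0$.

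\begin{thm}\label{g2thm}
The manifold $M$ is simply-connected and admits metrics with holonomy equal to $G_2$. The class $p_1(M)$ takes values in $40\Z$ on $H_4(M,\Z)$.
\end{thm}

\begin{thm}\label{cythm}
There is a simply-connected smooth projective 3-fold $X$ with trivial canonical bundle, homotopy equivalent to $X_0$, such that $h^{1,1}(X)=h^{2,1}(X)=1$. The class $c_2(X)$ takes values in $20\Z$ on $H_4(X,\Z)$.
\end{thm}

Both theorems will be deduced in \S\ref{topsec} from a computation on $B$. Let $j:B\setminus L\to B$ be the inclusion. For a real or complex representation $U$ of $G$ with finite image, regarded as a local system on $B\setminus L$, put
\[
\cH^k(U)=H^k(B,j_*U).
\]
The deck group $D$ acts on these spaces.

\begin{prop}\label{cohprop}
\textup{(i)} If $U$ is the character $\varpi^\epsilon$ or the representation $r_1$, then $\cH^k(U)=0$ for all $k$.

\textup{(ii)} $\cH^0(\rho)=\cH^3(\rho)=0$. The spaces $\cH^1(\rho)$ and $\cH^2(\rho)$ are one-dimensional, and $\Z_5$ acts trivially on them.
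\end{prop}

\subsection{Proof of Proposition \ref{cohprop}}

Let $\hat B\to B$ be a finite Galois branched cover that trivializes $U$, with group $\Gamma$. Then $\cH^k(U)=(H^k(\hat B)\otimes U)^\Gamma$. As $\hat B$ is a closed oriented 3-manifold, $\cH^{3-k}(U)$ is dual to $\cH^k(U^*)$, and $U^*$ is the complex conjugate of $U$. So it suffices to treat $k=0$ and $k=1$. In our three representations $a$ and $b$ have order $3$, so $G'$ has the same image as $G$. There are no invariant vectors, so $\cH^0=0$.

For $k=1$ we work over $\C$ and push forward to $S^3$. This replaces $U$ by $U\otimes\C[D]$. The eigenspaces of the deck action of $\Z_5$ give
\[
\cH^1(U)=\bigoplus_{\eta^5=1}H^1\bigl(S^3,j_*(U\otimes D_\eta)\bigr).
\]
Here $j$ now denotes the inclusion of the knot complement, and $D_\eta=\C^2$ is the representation in which $a$ swaps the coordinates, $h=\diag(\eta,\eta^{-1})$ and $c=\diag(\eta^2,\eta^{-2})$.

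Write $W=U\otimes D_\eta$. By the Leray sequence of $j$, the space $H^1(S^3,j_*W)$ consists of the classes in $H^1(G,W)$ that vanish on the subgroup $\langle a\rangle$. Each such class is represented by a cocycle $\xi$ with $\xi(a)=0$. If $\xi(b)=v$ then $\xi(h)=(a^{-1}-h)v$, and the relation \eqref{pres} reads $\xi(h)=v+b\,\xi(h)$. This is the equation $\Psi v=0$, where
\[
\Psi=a^{-1}+ha-(1+c+h).
\]
As $W$ has no $G$-invariants, the coboundaries with $\xi(a)=0$ form a space isomorphic to the fixed space $W^a\cong U^{a^2}=U^a$. Hence
\begin{equation}\label{dimh1}
\dim H^1(S^3,j_*W)=\dim\Ker\Psi-\dim U^a .
\end{equation}
On $W=U\oplus U$, the kernel of $\Psi$ consists of the pairs $(x,y)$ with
\begin{equation}\label{system}
P(\eta)x=Q(\eta)y,\qquad P(\eta^{-1})y=Q(\eta^{-1})x,
\end{equation}
where $P(\eta)=1+\eta^2c+\eta h$ and $Q(\eta)=a^{-1}+\eta ha$ act on $U$.

\smallskip
\emph{The character $\varpi^\epsilon$.} Here $a=\varpi$ and $c=h=1$. Put $m=\eta+\eta^{-1}$. The determinant of \eqref{system} is
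\[
(1+m)^2-(m-1)=m^2+m+2 .
\]
This is $8$ if $\eta=1$, and $3$ otherwise. So $\Ker\Psi=0$.

\smallskip
\emph{The representation $r_1$.} The eigenspaces of right multiplication by $\alpha$ split $r_1\otimes\C$ as $U\oplus\bar U$, where $U=\C^2$ and $g$ acts as $\varpi^{\epsilon(g)}p(g)\in\HH\otimes\C=\operatorname{End}U$. We have $\dim U^a=1$. By \eqref{lift},
\[
P(\eta)=1-\eta^2\qi-\eta\qj,\qquad P(\eta)^{-1}=\frac{1+\eta^2\qi+\eta\qj}{1+\eta^2+\eta^4}.
\]
So $\Ker\Psi$ is isomorphic to the kernel of the $2\times2$ matrix
\[
S=P(\eta^{-1})-Q(\eta^{-1})P(\eta)^{-1}Q(\eta).
\]
By \eqref{dimh1}, we need only show that $S\ne0$. Using
\[
a^{-2}=\varpi\alpha,\qquad a^{-1}ha=-\qi,\qquad (ha)^2=\half\varpi^2(-1-\qi-\qj+\qk),
\]
we find
\[
Q(\eta)Q(\eta^{-1})=\half(1+\qi+\qj)+\half(\varpi^2-\varpi)\qk-\eta^{-1}\qi-\eta\qj .
\]
The scalar part of a quaternion is half its trace, so
\[
\half\operatorname{tr}S=1-\half\operatorname{tr}\bigl(P(\eta)^{-1}Q(\eta)Q(\eta^{-1})\bigr)
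=1-\frac{1+\eta+\eta^2}{2(1+\eta^2+\eta^4)}=1-\frac1{2(1-\eta+\eta^2)} .
\]
This is non-zero, because $\half$ is not an algebraic integer. Part (i) follows.

\smallskip
\emph{The representation $\rho$.} Now $a$ permutes the basis of $\C^3$ cyclically, $c=\diag(1,-1,-1)$ and $h=\diag(-1,1,-1)$. Again $\dim U^a=1$. We have
\begin{align*}
P(\eta)&=\diag(1+\eta^2-\eta,\ 1-\eta^2+\eta,\ 1-\eta^2-\eta),\\
Q(\eta)y&=(y_2-\eta y_3,\ y_3+\eta y_1,\ y_1-\eta y_2).
\end{align*}
For $\eta=1$, the matrix $P^{-1}Q$ equals $1-nn^t$ with $n=(1,-1,1)^t$, and has eigenvalues $1,1,-2$. The solutions of \eqref{system} correspond to the fixed vectors of its square. So $\dim\Ker\Psi=2$, and this summand of $\cH^1(\rho)$ is one-dimensional.

For $\eta\ne1$ we apply the homomorphism $\Z[\eta]\to\Z/11$ with $\eta\mapsto3$ and $\eta^{-1}\mapsto4$. The system \eqref{system} becomes
\begin{align*}
7x_1&=y_2-3y_3,&6x_2&=y_3+3y_1,&0&=y_1-3y_2,\\
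2y_1&=x_2-4x_3,&0&=x_3+4x_1,&3y_3&=x_1-4x_2 .
\end{align*}
Suppose that $y_2=0$. Then successively $y_1=0$, $x_3=-4x_1$, $x_2=6x_1$ and $y_3=3x_1$. The first equation gives $16x_1=0$, so the solution is zero. Thus $\Psi$ has rank at least $5$ modulo $11$, and hence over $\C$. By \eqref{dimh1} the summands with $\eta\ne1$ vanish. This proves Proposition~\ref{cohprop}.

\section{Topology of the examples}\label{topsec}

We treat the two manifolds together. Let $f:Y\to B$ be either $M$ or $X_0$, with general fibre $V/\Lambda$ equal to $\HH/\Lambda_1$ or $\im\HH/\Lambda_{\mathrm{ev}}$. Over a neighbourhood of each component $\ell_1,\dots,\ell_5$ of $L$, the manifold $Y$ is an open subset of $(\R\times N\times T')/\Pi$. Here $N$ is the surface of Example~\ref{typeIV}, and $T'$ is the elliptic curve $E'$ or a circle.

\subsection{The fundamental group}

\begin{prop}\label{pi1prop}
$Y$ is simply-connected.
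\end{prop}

\begin{proof}
The set $f^{-1}(L)$ is a finite union of submanifolds of codimension at least $2$. So $\pi_1(Y)$ is a quotient of the fundamental group $\Lambda\rtimes G'$ of its complement. The subgroup $G'$ maps trivially, since the zero section extends over the simply-connected manifold $B$. As $G'$ and $G$ have the same image in $GL(V)$, the group $\pi_1(Y)$ is a quotient of $\Lambda/\Lambda'$, where $\Lambda'$ is the $G$-invariant subgroup generated by all $(1-g)\Lambda$, $g\in G$.

For $Y=M$, we have $r_1(c^2)=-1$, so $2\Lambda_1\subset\Lambda'$. On $\Z[\alpha]$ the map $1-a$ is multiplication by $1-\alpha^2$, which divides $3$. Hence $\Lambda'$ contains $\Z[\alpha]$. It is invariant under left multiplication by $\qi$ and $\qj$, so $\Lambda'=\Lambda_1$.

For $Y=X_0$, the group $\Lambda'$ contains $(1-a)(\qi+\qj)=\qi-\qk$. The orbit of this vector spans $\Lambda_{\mathrm{ev}}$.
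\end{proof}

\subsection{Real cohomology}

\begin{prop}\label{bettiprop}
The group $\Z_5$ acts trivially on $H^*(Y,\R)$, and
\[
b^2(M)=1,\quad b^3(M)=2,\qquad b^2(X_0)=1,\quad b^3(X_0)=4 .
\]
A generator of $H^2(M,\R)$ restricts to a non-zero anti-self-dual class on a smooth fibre.
\end{prop}

\begin{proof}
We first check that $R^qf_*\R=j_*\bigwedge^qV^*$. The pre-image of a small ball about a point of $L$ retracts to $(N_0\times T')/F$, whose cohomology is $H^*(N_0)^F\otimes H^*(T')$. By Lemma~\ref{Flem} and Example~\ref{typeIV}, $N_0$ is a wedge of three 2-spheres which $F$ permutes cyclically. So $H^*(N_0)^F$ is spanned by $1$ and the K\"ahler class. Restriction to a smooth fibre is therefore an isomorphism onto $(H^0(E)\oplus H^2(E))\otimes H^*(T')$. This is exactly the subspace fixed by the meridian, as required.

The Leray spectral sequence of $f$ thus has $E_2^{k,q}=\cH^k(\bigwedge^qV^*)$. For $Y=M$, the representations for $q=1$ and $q=3$ are isomorphic to $r_1$. The self-dual part of $\bigwedge^2V^*$ is $\rho$. The anti-self-dual part is the sum of a trivial line and the real 2-plane underlying $\varpi^\epsilon$. For $Y=X_0$, the representations for $q=1$ and $q=2$ are isomorphic to $\rho$. By Proposition~\ref{cohprop}, the dimensions of $E_2^{k,q}$ are as follows.
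\[
\begin{array}{c|cccc}
M&k=0&1&2&3\\\hline
q=4&1&0&0&1\\3&0&0&0&0\\2&1&1&1&1\\1&0&0&0&0\\0&1&0&0&1
\end{array}
\qquad\qquad
\begin{array}{c|cccc}
X_0&k=0&1&2&3\\\hline
q=3&1&0&0&1\\2&0&1&1&0\\1&0&1&1&0\\0&1&0&0&1
\end{array}
\]
The finite group $\Z_5$ acts trivially on every entry, and hence on $H^*(Y,\R)$.

Since $f$ has a section, all differentials into the row $q=0$ vanish. For $M$ it follows that the entries of total degree at most $3$ survive. This gives $b^2(M)$, $b^3(M)$ and the last assertion. For $X_0$ it gives $b^2=1$. The table shows that $\chi(X_0)=0$, so $b^3(X_0)=4$ by Poincar\'e duality.
\end{proof}

\subsection{The first Pontryagin class}

Over $\ell_m$, the triple points of the singular fibres form a closed submanifold
\[
Z_m=(\R\times\{o\}\times T')/\Pi\subset Y
\]
of codimension $4$. It is co-oriented by the complex orientation of $N$. Let $\zeta_m\in H^4(Y,\R)$ be its Poincar\'e dual, which is an integral class.

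\begin{prop}\label{p1prop}
In $H^4(Y,\R)$ we have $p_1(Y)=-8(\zeta_1+\dots+\zeta_5)=-40\,\zeta_1$.
\end{prop}

\begin{proof}
Enlarge $B$ as in \S\ref{gluesub}. Give $Y$ the metric which is the local product of $(N,\omega_1)$ with a flat metric near $f^{-1}(L)$, and is flat elsewhere. Its Pontryagin form is induced by the Pontryagin form $\nu=c_1^2-2c_2$ of $(N,\omega_1)$. This form is $K$-invariant and has compact support.

The Chern form $c_1$ is a multiple of $\ddb\log(2\omega_1^2/\sigma\we\bar\sigma)$. The logarithm has compact support, so $\int_Nc_1^2=0$. The form $c_2$ is the Euler form, and we apply the Chern--Gauss--Bonnet theorem to $\{|w|\le R\}$. Along the boundary the metric is flat and the second fundamental form has rank one, so the boundary term vanishes. Hence $\int_Nc_2=\chi(N)=4$, and $\int_N\nu=-8$.

Let $\delta_o$ be a $K$-invariant 4-form of integral $1$ supported near $o$. Then $\nu+8\delta_o=d\gamma$ for a compactly supported $\gamma$, which we may average over $K$. For large $R$, the forms $\gamma$ and $\delta_o$ descend to the part of $Y$ near $f^{-1}(\ell_m)$ and extend by zero. The form $\delta_o$ becomes a Thom form of $Z_m$. This proves the first equality.

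The group $\Z_5$ permutes the co-oriented submanifolds $Z_m$ cyclically. By Proposition~\ref{bettiprop} it acts trivially on $H^4(Y,\R)$, so the five classes $\zeta_m$ are equal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{g2thm}]
By Theorem~\ref{existthm}, $M$ has torsion-free $G_2$-structures. Their holonomy is $G_2$ by Proposition~\ref{pi1prop}. The claim about $p_1$ is Proposition~\ref{p1prop}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cythm}]
By Theorem~\ref{existthm}, $S^1\times X_0$ has a torsion-free $G_2$-structure. Its metric is Ricci-flat. By the Cheeger--Gromoll theorem \cite{CG}, the universal cover is isometric to $\R^k\times X$, with $X$ compact and simply-connected. This cover is diffeomorphic to $\R\times X_0$. So $k=1$, and $X$ is homotopy equivalent to $X_0$ by a map that preserves $p_1$.

The stabilizer in $G_2$ of a vector is $SU(3)$, so $X$ is a K\"ahler 3-fold with trivial canonical bundle. Serre duality gives $h^{0,2}=h^{0,1}=0$, so $X$ is projective. By Proposition~\ref{bettiprop}, $h^{1,1}=b^2=1$ and $2+2h^{2,1}=b^3=4$. Finally $p_1=-2c_2$, so Proposition~\ref{p1prop} gives the claim about $c_2$.
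\end{proof}

\section{Obstructions to pulling apart}\label{pullsec}

\subsection{K3 surfaces}

The following consequences of Theorem~\ref{g2thm} do not depend on a choice of metric.

\begin{thm}\label{nok3}
Let $M'$ be a smooth manifold homeomorphic to $M$.
\begin{enumerate}
\item There is no immersion of a K3 surface in $M'$ with trivial normal bundle.
\item No immersed K3 surface in $M'$ is coassociative, for any $G_2$-structure.
\end{enumerate}
\end{thm}

\begin{proof}
Rational Pontryagin classes are topological invariants \cite{novikov}, so $p_1(M')$ takes values in $40\Z$. Let $\Sigma$ be an immersed K3 surface with its complex orientation. It has signature $-16$ and Euler characteristic $24$, so $p_1(T\Sigma)[\Sigma]=-48$. If the normal bundle is trivial, then $p_1(M')[\Sigma]=-48$.

If $\Sigma$ is coassociative, then its normal bundle is isomorphic to $\bigwedge^2_+T^*\Sigma$ or $\bigwedge^2_-T^*\Sigma$, according to the orientation \cite{mclean}. These bundles have Pontryagin numbers $-48\pm48$. So $p_1(M')[\Sigma]$ is $-48$ or $-144$. Neither is divisible by $40$.
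\end{proof}

\begin{cor}\label{nofib}
No smooth map from $M'$ to a 3-manifold has a K3 surface as a regular fibre, and no two-sided hypersurface in $M'$ is finitely covered by $T^2\times K3$. In particular, $M$ is not homeomorphic to a twisted or extra-twisted connected sum, nor to the total space of a Kovalev--Lefschetz fibration in the sense of \cite{donaldson}.
\end{cor}

\begin{proof}
In each case we would obtain an immersed K3 surface with trivial normal bundle.
\end{proof}

\subsection{The moduli space and other cross-sections}

We recall some facts from \cite[\S5]{kovalev03} and \cite[\S6]{KN}. Suppose that $M$ is the generalized connected sum of a matching pair of exponentially asymptotically cylindrical $G_2$-manifolds. Their common cross-section is a compact Calabi--Yau 3-fold $(W,\omega)$, possibly with holonomy smaller than $SU(3)$. For large $T$, gluing gives a torsion-free $G_2$-structure $\Phi_T$ on $M$ with a neck of length about $2T$. Rescaled to unit diameter, these metrics converge to an interval. Their cohomology classes are
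\begin{equation}\label{ray}
[\Phi_T]=\text{const}+2T\,\delta[\omega],
\end{equation}
where $\delta:H^2(W)\to H^3(M)$ is the Mayer--Vietoris coboundary map.

Let $\cM$ be the connected component that contains our path $\varphi_s$, in the moduli space of torsion-free $G_2$-structures on $M$ modulo diffeomorphisms isotopic to the identity. We say that $(M,\varphi_s)$ can be \emph{pulled apart along $W$} if $\cM$ contains such a family $\Phi_T$.

\begin{thm}\label{pullthm}
The period map $\cM\to H^3(M,\R)$ is injective, and $(M,\varphi_s)$ cannot be pulled apart along any Calabi--Yau 3-fold whose holonomy is a proper subgroup of $SU(3)$.
\end{thm}

\begin{proof}
Let $e$ generate $H^2(M,\R)$. Every $\varphi\in\cM$ satisfies
\[
p_1(M)\cup[\varphi]<0,\qquad e^2\cup[\varphi]<0
\]
by \cite[\S10.2]{joyce00}. Rescaling therefore identifies $\cM$ with $\R_{>0}\times\cM_1$, where $\cM_1$ is the pre-image of
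\[
\mathcal A=\{x\in H^3(M,\R):p_1(M)\cup x=-1\}.
\]
By Proposition~\ref{bettiprop}, $\mathcal A$ is an affine line. The period map is a local diffeomorphism \cite[Theorem 10.4.4]{joyce00}. A local diffeomorphism from a connected 1-manifold to a line is injective, which proves the first claim.

The class $p_1(M)$ vanishes on a smooth fibre of $f$, so the direction of $\mathcal A$ is the Poincar\'e dual of that fibre. The class $e^2$ does not vanish on the fibre, again by Proposition~\ref{bettiprop}. So the inequality $e^2\cup x<0$ confines the image of $\cM_1$ to a half-line in $\mathcal A$.

By the formulae of \S\ref{gluesub}, the integral of $\varphi_s$ over the zero section tends to $\pm\operatorname{vol}(B)$ as $s\to0$, while its integral over $Z_1$ is $O(s^2)$. By Proposition~\ref{p1prop}, $p_1(M)\cup[\varphi_s]=O(s^2)$. Hence the point of $\mathcal A$ defined by $\varphi_s$ tends to infinity along the half-line.

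Suppose that $(M,\varphi_s)$ can be pulled apart along $W$, and that the holonomy of $W$ is not $SU(3)$. Then $W$ is either flat or finitely covered by $T^2\times K3$. The second case is excluded by Corollary~\ref{nofib}, so $W$ is flat. Then
\[
p_1(M)\cup\delta[\omega]=\pm\int_Wp_1(W)\we\omega=0,\qquad
[\Theta(\Phi_T)]\cup\delta[\omega]\to\pm\half\int_W\omega^3\ne0 .
\]
In particular $\delta[\omega]\neq0$. By \eqref{ray}, the points of $\mathcal A$ defined by $\Phi_T$ cover all of the half-line outside a bounded set.

By injectivity, for each small $s$ the structure $\varphi_s$ is isomorphic up to scale to some $\Phi_{T(s)}$, with $T(s)\to\infty$ as $s\to0$. At unit diameter the former converge to a rescaling of the 3-dimensional space $B$, and the latter to an interval. This is a contradiction.
\end{proof}

\begin{rmk}
The case left open is that of a cross-section $W$ with holonomy exactly $SU(3)$. By Theorem~\ref{g2thm}, $c_2(W)$ would have to be divisible by $20$ modulo torsion. Theorem~\ref{cythm} shows that such 3-folds exist, so this condition alone does not settle the question.
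\end{rmk}

\begin{thebibliography}{99}

\bibitem{baraglia} D.~Baraglia, \emph{Moduli of coassociative submanifolds and semi-flat $G_2$-manifolds}, J. Geom. Phys. \textbf{60} (2010).

\bibitem{BHPV} W.~Barth, K.~Hulek, C.~Peters and A.~Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem{braun} V.~Braun, \emph{The 24-cell and Calabi--Yau threefolds with Hodge numbers $(1,1)$}, arXiv:1102.4880.

\bibitem{CCM} P.~Candelas, A.~Constantin and C.~Mishra, \emph{Calabi--Yau threefolds with small Hodge numbers}, arXiv:1602.06303.

\bibitem{CG} J.~Cheeger and D.~Gromoll, \emph{The splitting theorem for manifolds of nonnegative Ricci curvature}, J. Differential Geom. \textbf{6} (1971).

\bibitem{CVZ} G.~Chen, J.~Viaclovsky and R.~Zhang, \emph{Collapsing Ricci-flat metrics on elliptic K3 surfaces}, Comm. Anal. Geom. \textbf{28} (2020).

\bibitem{CY} S.-Y.~Cheng and S.-T.~Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. \textbf{28} (1975).

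\bibitem{CHNP} A.~Corti, M.~Haskins, J.~Nordstr\"om and T.~Pacini, \emph{$G_2$-manifolds and associative submanifolds via semi-Fano 3-folds}, Duke Math. J. \textbf{164} (2015).

\bibitem{CGN} D.~Crowley, S.~Goette and J.~Nordstr\"om, \emph{An analytic invariant of $G_2$ manifolds}, arXiv:1505.02734.

\bibitem{CN} D.~Crowley and J.~Nordstr\"om, \emph{New invariants of $G_2$-structures}, Geom. Topol. \textbf{19} (2015).

\bibitem{donaldson} S.~Donaldson, \emph{Adiabatic limits of co-associative Kovalev--Lefschetz fibrations}, in Algebra, geometry, and physics in the 21st century, Progr. Math. \textbf{324}, Birkh\"auser, 2017.

\bibitem{dunbar} W.~Dunbar, \emph{Geometric orbifolds}, Rev. Mat. Univ. Complut. Madrid \textbf{1} (1988).

\bibitem{GW} M.~Gross and P.~M.~H.~Wilson, \emph{Large complex structure limits of K3 surfaces}, J. Differential Geom. \textbf{55} (2000).

\bibitem{GYZ} S.~Gukov, S.-T.~Yau and E.~Zaslow, \emph{Duality and fibrations on $G_2$ manifolds}, arXiv:hep-th/0203217.

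\bibitem{hein} H.-J.~Hein, \emph{Complete Calabi--Yau metrics from $\mathbb P^2\#9\bar{\mathbb P}^2$}, arXiv:1003.2646. See also \emph{Gravitational instantons from rational elliptic surfaces}, J. Amer. Math. Soc. \textbf{25} (2012).

\bibitem{HLM} H.~Hilden, M.~T.~Lozano and J.~M.~Montesinos-Amilibia, \emph{On a remarkable polyhedron geometrizing the figure eight knot cone manifolds}, J. Math. Sci. Univ. Tokyo \textbf{2} (1995).

\bibitem{joyce96} D.~Joyce, \emph{Compact Riemannian 7-manifolds with holonomy $G_2$. I, II}, J. Differential Geom. \textbf{43} (1996).

\bibitem{joyce00} D.~Joyce, \emph{Compact manifolds with special holonomy}, Oxford University Press, 2000.

\bibitem{JK} D.~Joyce and S.~Karigiannis, \emph{A new construction of compact torsion-free $G_2$-manifolds by gluing families of Eguchi--Hanson spaces}, J. Differential Geom. \textbf{117} (2021).

\bibitem{kovalev03} A.~Kovalev, \emph{Twisted connected sums and special Riemannian holonomy}, J. Reine Angew. Math. \textbf{565} (2003).

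\bibitem{KN} A.~Kovalev and J.~Nordstr\"om, \emph{Asymptotically cylindrical 7-manifolds of holonomy $G_2$ with applications to compact irreducible $G_2$-manifolds}, Ann. Global Anal. Geom. \textbf{38} (2010).

\bibitem{lee} N.-H.~Lee, \emph{Updates on Calabi--Yau manifolds from pairs of non-compact Calabi--Yau manifolds}, arXiv:2608.07694.

\bibitem{mclean} R.~McLean, \emph{Deformations of calibrated submanifolds}, Comm. Anal. Geom. \textbf{6} (1998).

\bibitem{nordstrom} J.~Nordstr\"om, \emph{Extra-twisted connected sum $G_2$-manifolds}, Ann. Global Anal. Geom. \textbf{64} (2023).

\bibitem{novikov} S.~P.~Novikov, \emph{Topological invariance of rational Pontrjagin classes}, Dokl. Akad. Nauk SSSR \textbf{163} (1965).

\bibitem{siu} Y.-T.~Siu, \emph{Lectures on Hermitian--Einstein metrics for stable bundles and K\"ahler--Einstein metrics}, Birkh\"auser, 1987.

\bibitem{TY} G.~Tian and S.-T.~Yau, \emph{Complete K\"ahler manifolds with zero Ricci curvature. I}, J. Amer. Math. Soc. \textbf{3} (1990).

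\bibitem{walsh} G.~Walsh, \emph{Great circle links and virtually fibered knots}, Topology \textbf{44} (2005).

\end{thebibliography}

\end{document}
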